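\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\on}{\operatorname}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\SL}{\on{SL}}
\newcommand{\GL}{\on{GL}}
\newcommand{\PSL}{\on{PSL}}
\newcommand{\PGL}{\on{PGL}}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\eps}{\epsilon}
\newcommand{\sig}{\sigma}
\newcommand{\f}{\frac}

\begin{document}

\title[Formulas of Verlinde type for Galois covers]
{Formulas of Verlinde type \\ for Galois covers in characteristic $p$}
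\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use a fixed point formula to count the tamely ramified
$\SL_2(\F_p)$-covers of a general pointed curve in characteristic $p$,
for all primes, all genera and all inertia types, and extend the count
to $\PSL_2(\F_p)$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we count Galois covers of algebraic curves whose Galois
group has order divisible by the characteristic. Over the complex
numbers, a formula of Frobenius expresses the number of covers with
given group and ramification as a sum over irreducible characters. By
Grothendieck's specialization theorem \cite{sga}, it remains valid in
characteristic $p$ for groups of order prime to $p$. For other groups
some covers have bad reduction, the number depends on the curve, and in
general no presentation of the fundamental group is known from which to
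read it off. Finding the number for a general curve is an open problem.
We solve it for $\SL_2(\F_p)$ and $\PSL_2(\F_p)$, in every genus and
with arbitrary tame ramification. The answers are Theorems \ref{th:main}
and \ref{th:psl}. For example, a general curve of genus two in
characteristic $5$ has $316$ connected \'etale covers with group $A_5$,
against $2016$ in characteristic zero.

For groups with a normal Sylow $p$-subgroup the question is governed by
generalized Hasse--Witt invariants; see Nakajima \cite{na}, B.~Zhang
\cite{zb}, Raynaud \cite{ra1}, Bouw \cite{bo} and Pacheco--Stevenson
\cite{ps}. Beyond this case there are existence results, such as those
of Stevenson \cite{st}, and counts for covers of the projective line
based on Raynaud's theory of stable reduction \cite{ra2}. In particular
the case of $\SL_2(\F_p)$-covers of the line with three branch points is
due to Bouw--Wewers \cite{bw1}, and certain families with four branch
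points are treated in \cite{bw2,bos}. We know of no earlier formula
valid in all genera for a non-solvable group of order divisible by $p$.

Our problem can also be phrased in terms of vector bundles. By Katz
\cite{ka} and Lange--Stuhler \cite{ls}, representations of the
fundamental group over $\F_p$ are bundles fixed by Frobenius pull-back.
Ducrohet--Mehta \cite{dm} proved that the periodic bundles are dense in
the moduli space, and Li--Tian \cite{lt} recently enumerated them on
elliptic curves. In higher genus pull-back is only a rational map. Its
degree in rank two was found by Osserman \cite{os} and Lange--Pauly
\cite{lp} for genus two, and by Kondo--Wakabayashi \cite{kw} and
S.~Zhang \cite{zs} in general. We will not need these results.

Our computation resembles the proof of Verlinde's formula
by Alekseev, Meinrenken and Woodward \cite{amw}. They pass from the
moduli space to a larger smooth space on which a maximal torus acts,
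with fixed point sets that are themselves tori. The invariant becomes a
finite sum, in which each handle contributes a volume factor and each
marking a character. We do the same for the fixed points of Frobenius,
the larger space being the stack of all parabolic bundles. The roots of
unity of Verlinde's formula get deformed along the way, as they do in
the formulas of Witten \cite{wi} and Teleman--Woodward \cite{tw}.

Two ideas are borrowed from other work. We compactify the space of isomorphisms
$F^*E\to E$ by letting them drop rank, as in Drinfeld's work on shtukas
\cite{dr} and Beauville's formula for the diagonal \cite{be}. To show
that nothing is added for a general curve, we adapt the argument by
which Heu \cite{he} and Biswas--Heu--Hurtubise \cite{bhh} prove
stability along isomonodromic deformations.

\vskip.2in
\begin{center}{\bf Notation.}\end{center}
\vskip.1in

We work over an algebraically closed field $k$ of characteristic $p>0$,
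and put
$$ G=\SL_2(\F_p),\qquad a=p-1,\qquad b=p+1. $$
The absolute Frobenius of any scheme or stack is written $F$. A pointed
curve is {\em general} if it lies in a suitable dense open subset of the
moduli stack. Cohomology is $l$-adic with rational coefficients,
$\{t\}$ is the fractional part of $t$, and $\oint$ includes the factor
$1/2\pi i$. The following symbols are defined later.
\begin{tabbing}
\indent \= $\tau_j$, $H_j$, $\omega_j$\qquad \= \kill
\> $C(\kappa,m)$ \> non-central inertia type; \ref{sec:types}\\
\> $\Bun$, $N$ \> stack of parabolic bundles, stable moduli space;
   \ref{sec:mod}\\
\> $P$, $P_N$ \> spaces of non-zero maps $F^*E\to E$; \ref{sec:maps}\\
\> $\Xi$ \> push-forward of the virtual class of $P$; \ref{sec:vir}\\
\> $J_{\sig,n}$ \> Jacobian of split bundles; \ref{sec:fixed}\\
\> $\tau_j$, $H_j$, $\omega_j$ \> data of the counting formula;
   \ref{sec:main}
\end{tabbing}

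\section{Covers as fixed points of Frobenius}

\subsection{Inertia types}\label{sec:types}
Let $X$ be a smooth, connected, projective curve of genus $g\ge0$ with
distinct points $x_1,\ldots,x_r$. The tame inertia group at a point is
canonically $\varprojlim\mu_n(k)$. An {\em inertia type} is a conjugacy
class of continuous homomorphisms from this group to $G$. There are $p$
of them. The central types are the trivial type $1$ and, for $p$ odd,
the type $-1$ with image $\{\pm1\}$. The others are the types
$$ C(\kappa,m),\qquad \kappa=\pm1,\quad m\in\Z,\quad 0<m<\f{p-\kappa}{2}, $$
in which $\zeta\in\mu_{p-\kappa}$ acts with eigenvalues $\zeta^{\pm m}$.

Given types $C_1,\ldots,C_r$ and a character
$\delta:\pi_1(X)\to\F_p^\times$, let
$$ \Hom_\delta(X;C_1,\ldots,C_r) $$
be the set of continuous homomorphisms
$\pi_1(X-\{x_1,\ldots,x_r\})\to\GL_2(\F_p)$ with determinant $\delta$
that are tame of type $C_i$ at $x_i$. For $\delta=1$ this is the set of
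pointed, possibly disconnected $G$-covers with the given ramification.

Points of type $1$ can be forgotten, and two points of type $-1$ can be
removed by twisting with a quadratic character. Until Section
\ref{sec:main} we therefore assume that $C_i=C(\kappa_i,m_i)$ for
$i=1,\ldots,r$, and that there is exactly one more point $x_0$, of
central type
$$ \eps=(-1)^e,\qquad e\in\{0,1\}. $$
If $e=0$ the point $x_0$ is auxiliary, and if $e=1$ then $p$ is odd. We
denote the resulting set of homomorphisms by $\HH$, and the subset of
upper triangular ones by $\HH^\triangle$. Put
$$ \theta_i=\f{m_i}{p-\kappa_i}\in(0,\tfrac12),\qquad\text{so that}\quad
p\theta_i\equiv\kappa_i\theta_i \mod \Z. $$

\subsection{The moduli space of parabolic bundles}\label{sec:mod}
Let $\X\to X$ be the orbifold curve with stabilizer $\mu_{p-\kappa_i}$
at $x_i$, and $\mu_2$ at $x_0$ if $e=1$. A line bundle on $\X$ has a
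rational degree, and a weight in $\mathbb{Q}/\Z$ at each orbifold point.
Taking its direct image on $X$ lowers the degree by the sum of the
fractional parts of the weights.

Local systems of $\F_p$-vector spaces are equivalent to vector bundles
$E$ with an isomorphism $F^*E\to E$ (see \cite[Proposition 4.1.1]{ka}
and \cite{ls}). This statement is \'etale local, so it applies to $\X$.
Let $M\cong F^*M$ be the line bundle defined by $\delta$.

Let $\Bun$ be the stack of pairs $(E,\ell)$, where $E$ is a rank two
bundle on $\X$ with an isomorphism $\det E\cong M$, having weights
$\pm\theta_i$ at $x_i$ and $e/2,e/2$ at $x_0$, and where
$\ell\subset E_{x_0}$ is a line. In the language of parabolic bundles,
such a pair is a bundle on $X$ with fixed determinant of degree $e$,
together with lines $\ell_0=\ell,\ell_1,\ldots,\ell_r$ in the fibers at
the marked points. Here $\ell_i$ carries the weight $+\theta_i$ for
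$i\geq 1$. In particular $\Bun$ is smooth, and
$(E,\ell)\mapsto(F^*E,F^*\ell)$ is a morphism from $\Bun$ to itself.

We call $(E,\ell)$ {\em stable} if $E$ is semistable and no line
subbundle of degree zero has fiber $\ell$ at $x_0$. This is parabolic
stability for a very small weight $\theta_0>0$ at $x_0$, and it
coincides with semistability for that weight. Stable pairs have only
scalar endomorphisms, and their moduli space $N$ is smooth and
projective of dimension $3g-2+r$, or empty \cite{ms}. The corresponding
open substack of $\Bun$ is a $\mu_2$-gerbe over $N$, and has the same
cohomology.

\subsection{Frobenius maps}\label{sec:maps}
Let $P\to\Bun$ be the projective morphism whose fiber at $(E,\ell)$
consists of the non-zero maps
$$ \varphi:\,F^*E\to E,\qquad \varphi(F^*\ell)\subset\ell, $$
up to scalars. Its stable part descends to a projective scheme
$P_N\to N$. Since $\det\varphi$ is a constant, $\varphi$ is either
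invertible or of generic rank one.

\begin{proposition}\label{prop:dict}
The points of $P_N$ with $\varphi$ invertible are isolated and reduced.
Their number is
$$ \f{\#\HH-\#\HH^\triangle}{p(p-1)}. $$
\end{proposition}

\begin{proof}
Let $(E,\varphi)$ come from a local system. Then $E$ is semistable of
degree zero, because a finite \'etale cover trivializes it. The lines
$\ell$ with $\varphi(F^*\ell)=\ell$ are the $\F_p$-lines in the stalk at
$x_0$. Two different line subbundles of degree zero in $E$ are
complementary. So at most one has fiber $\ell$, and that one is
preserved by $\varphi$. Thus $(E,\ell)$ is stable exactly when the line
is not invariant under monodromy.

Rescaling $\varphi$ does not change the isomorphism class of
$(E,\varphi)$. The points in question are therefore the orbits on
$\HH-\HH^\triangle$ of the upper triangular subgroup of $\PGL_2(\F_p)$.
This group has order $p(p-1)$, and it acts freely since stable pairs are
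simple.

In a first order deformation of $(E,\ell,\varphi)$, the pair
$(F^*E,F^*\ell)$ is constant. If $\varphi$ is invertible, then
$(E,\ell)$ is constant too, and $\varphi$ changes by a scalar. Hence the
tangent space to $P_N$ vanishes.
\end{proof}

\subsection{General curves}
The next result is the only place where we vary the curve.

\begin{proposition}\label{prop:general}
If $(X,x_0,\ldots,x_r)$ is general, then $\varphi$ is invertible at
every point of $P_N$.
\end{proposition}

\begin{proof}
A map $\varphi$ of generic rank one is given by a line subbundle
$K\subset F^*E$ and a non-zero map $s:\,Q\to E$, where $Q=F^*E/K$.

We first show that $K$ is not preserved by the canonical connection
$\nabla$ on $F^*E$. Otherwise $K=F^*K_0$ for a subbundle $K_0\subset E$,
by Cartier descent. Semistability of $E$ gives $\deg K_0\le0$ and
$\deg Q\le0$. As $\deg Q=-p\deg K_0$, both degrees are zero and $s$
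vanishes nowhere. The condition $\varphi(F^*\ell)\subset\ell$ now says
that $\ell$ is the fiber of $K_0$ or of $s(Q)$, contradicting stability.
Thus the second fundamental form
\begin{equation}\label{eq:second}
T_\X\to\cHom(K,Q)
\end{equation}
is non-zero. Its cokernel is torsion, so it is surjective on $H^1$.

The stack of tuples $(X,x_0,\ldots,x_r,\delta)$ is finite \'etale over
the stack of pointed curves. Let $\M$ be a connected smooth chart for
it. Consider the stack $\mathcal{S}$ of tuples $(u,E,K,s)$, with
$u\in\M$, with $(E,K,s)$ as above on the corresponding curve, and with
\eqref{eq:second} non-zero. We claim that
\begin{equation}\label{eq:dim}
\dim\mathcal{S}\le\dim\M.
\end{equation}
It is enough to bound the dimension of the space of first order
deformations, minus that of the infinitesimal automorphisms.

Let $\X_t$ be a deformation over $k[t]/t^2$, glued by $1+t\xi_{ij}$ for a
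cocycle of vector fields $\xi_{ij}$. The Frobenius of $\X_t$ factors
through $\X$. Hence for any deformation $E_t$ of $E$, the bundle
$F^*E_t$ depends only on $\X_t$. It is glued by $1+t\nabla_{\xi_{ij}}$.
The obstruction to extending $K$ is therefore the image of $[\xi_{ij}]$
under \eqref{eq:second}, and the extensions form a torsor under
$\Hom(K,Q)$. Since $T_u\M\to H^1(T_\X)$ is onto, the deformations of
$(u,K)$ form a vector space of dimension
$$ \dim\M+\chi(\cHom(K,Q)). $$
With $u$ and $K$ held constant, the deformations and automorphisms of
$(E,s)$ are computed by the two-term complex
$$ \mathfrak{sl}(E)\to\cHom(Q,E),\qquad \psi\mapsto\psi\circ s. $$
This map is generically onto, so the complex has no second
hypercohomology. It contributes
$\chi(\cHom(Q,E))-\chi(\mathfrak{sl}(E))$. Now $E$ and $K\oplus Q$ have
the same rank, degree and weights. By Riemann--Roch,
$$ \chi(\mathfrak{sl}(E))=\chi(\cHom(K,Q))+\chi(\cHom(Q,E)), $$
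and \eqref{eq:dim} follows. On the substack where $s(x_0)=0$, the same
argument applies with $\cHom(Q,E)(-x_0)$ and gives the bound $\dim\M-2$.

It remains to choose $\ell$. If $s(x_0)\ne0$, then either
$F^*\ell=K_{x_0}$ or $\ell$ is the image of $s(x_0)$, which leaves at
most two choices. If $s(x_0)=0$ the choices form a projective line. In
both cases the dimension stays at most $\dim\M$. Stable objects of
$\Bun$ have finite automorphism groups, and passing to $P_N$ divides out
the scalings of $s$. So the non-invertible locus in the family of
schemes $P_N$ over $\M$ has dimension at most $\dim\M-1$, and does not
dominate $\M$.
\end{proof}

\subsection{Reducible representations}
If all $\kappa_i=1$, let $\Sigma_0$ be the set of $\sig\in\{\pm1\}^r$
with $\sum\sig_i\theta_i\in\Z+e/2$. Otherwise let $\Sigma_0$ be empty.
Put $\nu(\sig)=\sum_i\{2\sig_i\theta_i\}$.

\begin{proposition}\label{prop:borel}
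For a general pointed curve,
$$ \#\HH^\triangle=a^{2g}\sum_{\sig\in\Sigma_0}p^{\,g+\nu(\sig)}. $$
\end{proposition}

\begin{proof}
The diagonal entries of an element of $\HH^\triangle$ correspond to line
bundles $L$ and $L'=M\otimes L^{-1}$ with $L^{p-1}\cong\OO$. The weights
of $L$ are $\sig_i\theta_i$ and $e/2$ for some $\sig\in\Sigma_0$, and
each such $\sig$ occurs for $a^{2g}$ line bundles. The remaining entry
is an arbitrary $1$-cocycle of $\pi_1(\X)$ with values in the rank one
local system attached to $U=\cHom(L',L)$.

We claim that Frobenius is injective on $H^1(U)$. (For this see also
\cite{na,zb,bo}.) If not, there is a non-split extension $E$ of $L'$ by
$L$ with $F^*E=F^*L\oplus K$. Define $\ell$ by $F^*\ell=K_{x_0}$. The
only line subbundle of degree zero in $E$ is $L$, so $(E,\ell)$ is
stable. The projection $F^*E\to F^*L\cong L\subset E$ then contradicts
Proposition \ref{prop:general}.

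By the Artin--Schreier sequence, the $i$th cohomology of the local
system has dimension $h^i(U)$ for $i=0,1$. The cocycles therefore form a
space of dimension $1-\chi(U)=g+\nu(\sig)$.
\end{proof}

\section{The fixed point formula}

In this section we express $\#P_N$ as the integral over $N$ of a class
defined on all of $\Bun$. The gain is that $\Bun$ contains split
bundles, on which a torus acts, and these determine the class.

\subsection{The virtual class}\label{sec:vir}
Let $V$ be the rank four bundle on $X\times\Bun$ whose local sections
are the maps $F^*E\to E$ over $\X$ taking $F^*\ell$ into $\ell$. Its
Euler characteristic along $X$ is $-(4g-3+r)$. Viewing $P$ as the
projectivized space of sections of $V$ gives an expected dimension that
is too small by $g$. We correct this using the quadratic form
$\det:\,V\to\OO$, which is non-zero on every fiber and non-degenerate
away from the marked points.

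Since $\det\varphi$ is constant on $X$, a section of $V$ is the same as a
scalar $\lambda\in\mathbb{A}^1$ together with a section of the
hypersurface $\{\det=\lambda\}\subset V$. Sections of such a family of
hypersurfaces carry a standard obstruction theory relative to
$\Bun\times\mathbb{A}^1$ (cf.\ \cite[Section 4]{ckm}), given by
$$ R\Gamma\big(X,\ V\xrightarrow{\ d\det_\varphi\ }\OO\big). $$
For $\varphi\ne0$ the arrow is generically onto, so the cohomology lies
in degrees $0$ and $1$ and the obstruction theory is perfect. Divide by
the scalars, which act on $\lambda$ with weight two. We obtain a perfect
obstruction theory for $P\to\Bun$, with virtual tangent bundle
\begin{equation}\label{eq:tvir}
R\Gamma(X,V)\otimes\OO(1)+\OO(2)^{\oplus g}-\OO
\end{equation}
of rank $-(3g-2+r)$. The associated virtual class \cite{bf,ma} commutes
with base change to smooth stacks. Let
$$ \Xi\in H^{2(3g-2+r)}(\Bun) $$
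be its push-forward. For a general pointed curve $P_N$ is finite and
reduced, by Propositions \ref{prop:dict} and \ref{prop:general}. Hence
\begin{equation}\label{eq:count}
\#P_N=\int_N\Xi.
\end{equation}

\subsection{The fixed point sets}\label{sec:fixed}
Let $\mathcal{E}$ be the universal parabolic bundle on $X\times\Bun$.
Write the K\"unneth decomposition of $c_2(\on{End}\mathcal{E})$ as
$2\alpha[\on{pt}]+4\psi-\beta$, define $\gamma$ by
$\psi^2=\gamma[\on{pt}]$, and put $y_i=c_1(\ell_i)$. The ring
$H^*(\Bun)$ is generated by $\alpha$, $\beta$, the $2g$ odd components
of $\psi$, and $y_0,\ldots,y_r$, subject only to $4y_i^2=\beta$. This is
the theorem of Atiyah--Bott \cite{ab} (see \cite{hs,gl} for positive
characteristic), combined with the projective bundle formula.

For $\sig\in\{\pm1\}^r$ and $n\in\Z+e/2$, let $J_{\sig,n}$ be the
variety of line bundles $L$ on $\X$ with weights $\sig_i\theta_i$ at
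$x_i$ and $e/2$ at $x_0$, and with
$$ \deg L=n+\sum_{i=1}^r\sig_i\theta_i. $$
It is a copy of the Jacobian $J$, whose theta class we denote by
$\vartheta$. It parametrizes the pairs
$(L\oplus ML^{-1},\,L_{x_0})$. The maximal torus $T$ of $\SL_2$ acts on
these pairs by automorphisms. With $y$ the equivariant parameter,
restriction from $H^*(\Bun)$ to $H_T^*(J_{\sig,n})$ is given by
\begin{equation}\label{eq:restrict}
\alpha\mapsto4(\vartheta-ny),\qquad \gamma\mapsto-8\vartheta y^2,\qquad
y_0\mapsto y,\qquad y_i\mapsto\sig_iy,
\end{equation}
and the components of $\psi$ go to $y$ times a basis of $H^1(J)$.

Thus the restriction $f_\sig(n,y)$ of a class $f$ is polynomial in $n$,
and $f$ is determined by these polynomials. If they involve $H^*(J)$
only through $\vartheta$, then $f$ is invariant under the symplectic
group of $H^1(X)$, and so it is a polynomial in $\alpha$, $\gamma$ and
the $y_i$.

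Define rational functions of a variable $v$ by
\begin{gather*}
A=\f{v+a}{v-a},\qquad B=\f{v+b}{v-b},\qquad R=A^aB^b,\\
D=(v^2-a^2)(v^2-b^2),\qquad H=\f{(p^2-1)^2-(p^2+1)v^2}{2}.
\end{gather*}
They satisfy
\begin{equation}\label{eq:logder}
R'/R=8H/D.
\end{equation}
For $n\in\Z+e/2$ we write $R^n$ for the rational function
$A^{an}B^{bn}$. Finally, put $c_i=1+\kappa_ip$ and
$$ \Pi_\sig=\prod_{i=1}^r\f{(v-\sig_ic_i)(AB)^{-\sig_im_i}}{-2\sig_i}. $$

Over $J_{\sig,n}$ the bundle $V$ is a sum of four line bundles $V_c$ of
$T$-weight $c\in\{\pm a,\pm b\}$. Up to a power of $M$, the bundle $V_c$
is the direct image of $L^c$, twisted by $\OO(-x_0)$ if $c=-b$. Its
degree is
\begin{equation}\label{eq:degrees}
d_c=cn+\sum_{i=1}^r\lfloor c\sig_i\theta_i\rfloor-
\begin{cases}1&\text{if }c=-b,\\0&\text{otherwise.}\end{cases}
\end{equation}
For $c=a,-a,b,-b$ the numbers $\lfloor c\theta_i\rfloor$ are
$m_i,-m_i,m_i,-m_i-1$ if $\kappa_i=1$, and $m_i-1,-m_i,m_i,-m_i$ if
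$\kappa_i=-1$. It follows that $\sum_cd_c=-r-1$ and
\begin{equation}\label{eq:product}
\prod_c(v+c)^{-d_c}=(v-b)\,R^{-n}\,\Pi_\sig\prod_{i=1}^r(-2\sig_i).
\end{equation}

\begin{proposition}\label{prop:local}
The restriction of $\Xi$ to $J_{\sig,n}$ is
$$ \Xi_\sig(n,y)=y^{3g-2+r}\oint\f{D^{g-1}}{(2v)^g}\,
\exp\Big(-\f{\vartheta vR'}{yR}\Big)\prod_c(v+c)^{-d_c}\ dv, $$
where the contour is a large circle minus a small circle, both centered
at $v=0$.
\end{proposition}

\begin{proof}
We apply the virtual fixed point formula \cite{gp} to the pull-back of
$P$ to $J_{\sig,n}$. Let $z$ be the equivariant Chern class of $\OO(1)$.
By Grothendieck--Riemann--Roch, the Euler class of
$-R\Gamma(V_c)\otimes\OO(1)$ is
$$ e_c(z)=(z+cy)^{g-1-d_c}\exp\Big(\f{c^2\vartheta}{z+cy}\Big). $$
The four weights are distinct, so the fixed point sets are the
projectivized spaces of sections of the $V_c$. On the set labeled by $c$
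the torus acts on $\OO(1)$ with weight $-c\ne0$. Hence the fixed part of
\eqref{eq:tvir} is $R\Gamma(V_c)\otimes\OO(1)-\OO$, which gives the
usual virtual class of a projectivized space of sections. A class $h(z)$
on this set pushes forward to the residue of $h(z)e_c(z)\,dz$ at
$z=-cy$. The moving part consists of the other three summands and of
$\OO(2)^{\oplus g}$. Therefore
$$ \Xi_\sig(n,y)=\sum_c\Res_{z=-cy}
\f{e_a(z)e_{-a}(z)e_b(z)e_{-b}(z)}{(2z)^g}\,dz. $$
The only finite pole omitted from this sum is $z=0$. Now put $z=vy$ and
use $\sum_cc^2/(v+c)=-vR'/R$.
\end{proof}

\subsection{Evaluation of the contributions}
Let $n_\sig$ be the least $n\in\Z+e/2$ with
$n+\sum\sig_i\theta_i\ge0$. Consider the rational $1$-form
\begin{equation}\label{eq:form}
\varpi=\f{\eps}{2}\,(b-v)\,H^{g-1}\sum_\sig
\f{\Pi_\sig R^{-n_\sig}}{1-R^{-1}}\ \f{dR}{R}.
\end{equation}
We will also need the sum
\begin{equation}\label{eq:pi}
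\Pi=\sum_\sig\Pi_\sig=\prod_{i=1}^r
\f{(v+c_i)(AB)^{m_i}-(v-c_i)(AB)^{-m_i}}{2}.
\end{equation}
It is an even function of $v$, and it is bounded at infinity because
$AB=1+O(1/v)$.

\begin{proposition}\label{prop:residue}
We have
$$ \int_N\Xi=\sum_{v\ne0,\infty}\Res_v\varpi+2^g\Res_{v=0}\varpi. $$
\end{proposition}

\begin{proof}
Near $v=\infty$ write $R^n=e^{nw}$ with $w(\infty)=0$. Near $v=0$, where
$A=B=-1$, write $R^n=\eps\,e^{nw}$ with $w(0)=0$. In both cases $w$ is
an odd function of $v$ with a simple zero at the given point, and
$w'=R'/R$. This shows that each of the two circles in Proposition
\ref{prop:local} contributes a polynomial in $n$, $\vartheta$ and
$y^{\pm1}$.

As $\Xi$ has top degree, $\int_N\Xi=\int_N\Xi\,e^{\alpha/4}$. We compute
this by Proposition \ref{prop:pairing} of the Appendix, one circle at a
time. The integral over $J$ is given by $\int_Je^{t\vartheta}=t^g$. The
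sum over $n$ is a geometric series, taken term by term in powers of $w$.
To make the resulting series in $w$ converge, we place $y$ on a fixed
small circle and choose the circles in $v$ so that $|w|<|y|$. Using
\eqref{eq:product}, each circle contributes
$$ \eps\oint\!\!\oint\Big(\!-\f D4\Big)^{g-1}\f{v-b}{(2v)^g}\,(y-vw')^g
\sum_\sig\f{\Pi_\sig R^{-n_\sig}e^{-n_\sig y}}{1-e^{-y-w}}\
\f{dy}{y}\,dv. $$
The contour in $y$ encloses two poles. By \eqref{eq:logder}, the residue
at $y=0$ is $\varpi$. At $y=-w$ the factor $R^{-n_\sig}e^{-n_\sig y}$
equals $1$ on the large circle and $\eps$ on the small one, for every
$\sig$. Calling this sign $\eps'$, the residue there is
$$ \tilde\varpi=-\eps\eps'\Big(\!-\f D4\Big)^{g-1}\f{v-b}{(2v)^g}\,
(-w-vw')^g\ \Pi\ \f{dv}{w}. $$
At infinity $w+vw'=O(v^{-3})$, so $\tilde\varpi=O(v^{-2})\,dv$. Hence
the large circle gives the sum of all finite residues of $\varpi$. At
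the origin $\varpi$ and $\tilde\varpi$ have at most simple poles, and
$w+vw'$ agrees with $2vw'$ to leading order. Thus
$\Res_0\tilde\varpi=-2^g\Res_0\varpi$, and the small circle gives
$(1-2^g)\Res_0\varpi$. Subtracting, we obtain the Proposition.
\end{proof}

\section{Verlinde formulas for $\SL_2(\F_p)$-covers}\label{sec:main}

For $j=1,\ldots,p$ let $\tau_j\ge0$ be the solution of
\begin{equation}\label{eq:bethe}
(p-1)\arctan\f{p-1}{\tau}+(p+1)\arctan\f{p+1}{\tau}=\pi j.
\end{equation}
The left side decreases from $\pi p$ to $0$, so $\tau_j$ exists and is
unique, and $\tau_p=0$. Put
$$ H_j=\f{(p^2-1)^2+(p^2+1)\tau_j^2}{2}\quad(j<p),\qquad H_p=(p^2-1)^2. $$
With $\eta_j=\arctan(a/\tau_j)+\arctan(b/\tau_j)$, define functions on
the set of inertia types by
\begin{align*}
\omega_j(C(\kappa,m))&=(1+\kappa p)\cos(2m\eta_j)+\tau_j\sin(2m\eta_j),\\
\omega_j(\pm1)&=(\pm1)^{j-1}.
\end{align*}
We can now state our main result.

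\begin{theorem}\label{th:main}
Let $(X,x_1,\ldots,x_r)$ be a general pointed curve of genus $g\ge0$ in
characteristic $p$, with $r\ge0$. For all inertia types $C_1,\ldots,C_r$
and every character $\delta:\,\pi_1(X)\to\F_p^\times$,
\begin{equation}\label{eq:main}
\#\Hom_\delta(X;C_1,\ldots,C_r)=(p^3-p)\sum_{j=1}^pH_j^{\,g-1}\,
\omega_j(C_1)\cdots\omega_j(C_r).
\end{equation}
\end{theorem}

\begin{proof}
The reductions of Section \ref{sec:types} do not change the right side
of \eqref{eq:main}, so we may keep the assumptions made there. We
evaluate the residues in Proposition \ref{prop:residue}. By
\eqref{eq:logder}, the finite poles of $\varpi$ lie among the solutions
of $R=1$ and the points $\pm a,\pm b$.

The equation $R=1$ reads
\begin{equation}\label{eq:poly}
(v+a)^a(v+b)^b=(v-a)^a(v-b)^b,
\end{equation}
and has degree $2p-1$. At $v=-i\tau$ we have $A=e^{2i\arctan(a/\tau)}$
and $B=e^{2i\arctan(b/\tau)}$. So the solutions are $0$ and
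$\pm i\tau_j$ for $j<p$, and all are simple. At $v=\pm i\tau_j$, for any
$j\le p$, we have $R^{-n_\sig}=\eps^j$ for all $\sig$, and
$\Pi=\prod_i\omega_j(C_i)$ by \eqref{eq:pi}. For $j<p$ the two points
together therefore contribute
$$ b\,\eps^{j-1}H_j^{\,g-1}\prod_{i=1}^r\omega_j(C_i). $$
Since $H_p=2H(0)$, the term $2^g\Res_0\varpi$ is given by the same
expression with $j=p$.

Next consider a point $v=-c$ with $c\in\{\pm a,\pm b\}$. We expand
$R^{-n_\sig}/(1-R^{-1})$ as $\sum_{n\ge n_\sig}R^{-n}$ if $c<0$, where
$R$ has a pole, and as $-\sum_{n<n_\sig}R^{-n}$ if $c>0$, where $R$ has
a zero. The form $H^{g-1}dR/R$ has a simple pole at $-c$. By
\eqref{eq:product}, the term labeled $(\sig,n)$ is regular unless
$d_c\ge0$. On the other hand $d_c\le c\deg L$ by \eqref{eq:degrees}. For
$c>0$ only terms with $\deg L<0$ occur, and they are regular. For $c<0$
only terms with $\deg L\ge0$ occur. These have $d_{-b}<0$, while
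$d_{-a}\ge0$ holds only if $\deg L=0$ and all $\kappa_i=1$.

So we are left with one term for each $\sig\in\Sigma_0$, having a simple
pole at $v=a$. For this term $d_{\pm a}=0$, $d_b=-\nu(\sig)$ and
$d_{-b}=\nu(\sig)-r-1$. Since
$\nu(\sig)=-2n+\#\{i:\sig_i=-1\}$, Equation \eqref{eq:product} gives
$$ (R^{-n}\Pi_\sig)(a)=(-p)^{\nu(\sig)}\prod_i\sig_i=\eps\,p^{\nu(\sig)}. $$
Moreover $H(a)=pa^2$, and $dR/R$ has residue $-a$. The residue of the
term is thus $-a^{2g-1}p^{\,g-1+\nu(\sig)}$. With \eqref{eq:count} and
Proposition \ref{prop:borel} we arrive at
$$ \#P_N=b\sum_{j=1}^p\eps^{j-1}H_j^{\,g-1}\prod_{i=1}^r\omega_j(C_i)
-\f{\#\HH^\triangle}{p(p-1)}. $$
The Theorem now follows from Propositions \ref{prop:dict} and
\ref{prop:general}.
\end{proof}

\begin{remarks}
\begin{enumerate}
\item
In characteristic zero, the number of pointed $G$-covers with local
monodromies in conjugacy classes $C_i$ is given by the formula of
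Frobenius,
\begin{equation}\label{eq:frob}
\#G\sum_{\chi}\Big(\f{\#G}{\chi(1)}\Big)^{2g-2}
\prod_{i=1}^r\f{\#C_i\,\chi(C_i)}{\chi(1)},
\end{equation}
with $\chi$ running over the irreducible characters. The term $j=p$ of
\eqref{eq:main} is exactly the term of the Steinberg character.
\item
For an arbitrary pointed curve, the right side of \eqref{eq:main} is an
upper bound, since specialization maps of tame fundamental groups are
surjective \cite{sga}.
\item
The sums are symmetric functions of the roots of \eqref{eq:poly}, and
can be evaluated without solving it. For a general curve of genus two,
Newton's identities give
$$ \f{\#\Hom(\pi_1(X),G)}{\#G}=\f{p^6+5p^4}{3}-3p^3+p^2-p+1. $$
\item
We prove nothing about larger finite fields or higher rank. The proof of
Proposition \ref{prop:general} uses that $F$ is applied only once, and
that $\cHom(K,Q)$ is a line bundle.
\end{enumerate}
\end{remarks}

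\subsection{The cases $p=2,3,5$}
Solving \eqref{eq:poly} gives the following values of $H_1,\ldots,H_p$.
\begin{center}
\begin{tabular}{c@{ : }l}
$p=2$ & $18,\ 9$.\\
$p=3$ & $192,\ 48,\ 64$.\\
$p=5$ & $H_{1},H_{3}=2030\pm130\sqrt{145}$, \
        $H_{2},H_{4}=630\pm30\sqrt{105}$, \ $H_5=576$.
\end{tabular}
\end{center}
For $p=2,3$ the group $G$ is an extension of $\Z/p$ by a group of order
prime to $p$, which provides an independent check. An ordinary curve has
$p^g$ homomorphisms $\pi_1(X)\to\Z/p$, and each has as many lifts to $G$
as in characteristic zero. For $p=2$ the total is
$$ 3^{2g}+(2^g-1)3^{2g-1}=6\,(18^{g-1}+9^{g-1}). $$
For $p=3$ it is
$$ 3^g\cdot8\,(64^{g-1}+16^{g-1})+24\cdot64^{g-1}
=24\,(192^{g-1}+48^{g-1}+64^{g-1}). $$
Both agree with \eqref{eq:main}.

\subsection{Covers with good reduction}
Lift $X$ to a smooth curve over the Witt vectors of $k$. An \'etale
cover of the geometric generic fiber has {\em good reduction} if it
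comes from an \'etale cover of $X$.

\begin{corollary}
Fix $g\ge2$, and for each $p$ take a general curve of genus $g$. As
$p\to\infty$, the proportion of connected \'etale $\SL_2(\F_p)$-covers
of its lift that have good reduction tends to
$$ \Big(\f{2}{\pi^2}\Big)^{g-1}\zeta(2g-2). $$
\end{corollary}

For $g=2$ the limit is $1/3$, and for $g=3$ it is $2/45$.

\begin{proof}
From \eqref{eq:bethe} we get $\tau_j\le2(p^2+1)/(\pi j)$, with
asymptotic equality for fixed $j$. So $H_j/p^6$ tends to
$2/(\pi j)^2$, and is bounded by a constant times $j^{-2}$. By dominated
convergence, $\#\Hom(\pi_1(X),G)$ is asymptotic to $p^{6g-3}$ times the
stated limit. By \eqref{eq:frob}, the corresponding number in
characteristic zero is asymptotic to $p^{6g-3}$.

By Dickson's classification, a proper subgroup of $G$ lies in one of
$p+1$ Borel subgroups, one of $O(p^2)$ torus normalizers, or one of
$O(p^3)$ subgroups of bounded order. In either characteristic a Borel
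subgroup receives $O(p^{4g-1})$ homomorphisms. Hence only
$O(p^{4g})=o(p^{6g-3})$ homomorphisms fail to be onto.
\end{proof}

\section{Extension to projective groups}

Let $p$ be odd and $G'=\PSL_2(\F_p)$. As in the Verlinde formula for
$\on{SO}(3)$ (see \cite{amw}), the sum over the two topological types of
bundles removes every other term.

\begin{theorem}\label{th:psl}
Let $(X,x_1,\ldots,x_r)$ be general. Let $C_1,\ldots,C_r$ be non-central
inertia types, of which $s$ have $\theta_i=1/4$. The number of tame
homomorphisms $\pi_1(X-\{x_1,\ldots,x_r\})\to G'$ whose inertia at $x_i$
is the image of $C_i$ equals
$$ \f{\#G'}{2^s}\sum_{j\ \mathrm{odd}}\Big(\f{H_j}{4}\Big)^{g-1}
\omega_j(C_1)\cdots\omega_j(C_r). $$
Furthermore,
$\#\Hom(\pi_1(X),\PGL_2(\F_p))=2^{2g}\,\#\Hom(\pi_1(X),G')$.
\end{theorem}

\begin{proof}
Remove one more general point $x_0$. An affine curve has no second
cohomology with coefficients in $\Z/2$, so every homomorphism to $G'$
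now lifts to $G$. The lifts are tame, have type $\pm1$ at $x_0$, and
differ by quadratic characters. There are $2^{2g}$ such characters with
any prescribed ramification at $x_1,\ldots,x_r$. A ramified twist at
$x_i$ replaces $\theta_i$ by $\f12-\theta_i$. Hence exactly $2^{2g+s}$
lifts have types $C_1,\ldots,C_r$. Adding \eqref{eq:main} for the two
types at $x_0$ and dividing by $2^{2g+s}$ gives the first claim.

A homomorphism $\pi_1(X)\to\PGL_2(\F_p)$ induces one of the $2^{2g}$
characters with values in $\F_p^\times/(\F_p^\times)^2$. Each of these
comes from a character $\delta$ of $\pi_1(X)$. Repeating the argument
with lifts to $\GL_2(\F_p)$ of determinant $\delta$, and using that
\eqref{eq:main} is independent of $\delta$, we obtain the second claim.
\end{proof}

\subsection{The case $G'=A_5$}
Take $p=5$, $g=2$ and $r=0$, and write
$h(\Gamma)=\#\Hom(\pi_1(X),\Gamma)$. Theorem \ref{th:psl} gives
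$h(A_5)=15\,(4060+576)=69540$. By Hall's inversion formula \cite{ha},
the number of surjections onto $A_5$ is
$$ h(A_5)-5h(A_4)-6h(D_5)-10h(S_3)+20h(\Z/3)+60h(\Z/2)-60, $$
where $D_5$ is dihedral of order $10$. As in the proof of Proposition
\ref{prop:borel}, $h(D_5)=2^4\cdot5^2$. The other four groups have order
prime to $5$, and \eqref{eq:frob} gives $5376$, $486$, $81$ and $16$.
The result is $37920$. Dividing by $\#\on{Aut}(A_5)=120$, we find $316$
connected \'etale Galois covers with group $A_5$. In characteristic
zero $h(A_5)=286140$ and $h(D_5)=2500$, and there are $2016$.

\appendix

\section{Intersection pairings on $N$}

Here we put the known intersection numbers on $N$ (cf.\ \cite{wi}) into
the form used above. A series $\sum_{n\ge n_0}q(n)e^{-ny}$ with $q$ a
polynomial stands for its meromorphic continuation in $y$.

\begin{proposition}\label{prop:pairing}
For every polynomial $f$ in $\alpha,\gamma,y_0,\ldots,y_r$,
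$$ \int_Nf\,e^{\alpha/4}=\eps\Res_{y=0}\ \sum_\sig
\f{\sum_{n\ge n_\sig}\int_Jf_\sig(n,y)\,e^{\vartheta-ny}}
{y\,(-4y^2)^{g-1}\prod_{i=1}^r(-2\sig_iy)}\ dy. $$
\end{proposition}

\begin{proof}
The space $N$ and its universal bundle lift to characteristic zero, so
we may work over $\mathbb{C}$. We prove the formula for all generic
weights $\theta_0,\ldots,\theta_r\in(0,\f12)$, with the inner sum taken
over the $n$ for which $n+\theta_0+\sum_{i\ge1}\sig_i\theta_i>0$.

Let $N_1$ be the moduli space of stable rank two bundles with fixed odd
determinant. Thaddeus \cite{th1} proved that for $i+2j+3l=3g-3$ and
$q=i+l+1-g$,
$$ \int_{N_1}\alpha^i\beta^j\gamma^l=(-1)^{g-l}\f{g!\,i!}{(g-l)!\,q!}\,
2^{2g-2-l}(2^q-2)\,\mathrm{B}_q. $$
Here $\mathrm{B}_q$ is the Bernoulli number, and the right side is zero
if $q<0$. By \eqref{eq:restrict} and the expansion
$1/\sinh t=-\sum_q(2^q-2)\mathrm{B}_q\,t^{q-1}/q!$, this is equivalent
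to
\begin{equation}\label{eq:odd}
\int_{N_1}f\,e^{\alpha/4}=\Res_{y=0}\ (-4y^2)^{1-g}
\sum_{n=\f12,\f32,\ldots}\int_Jf(n,y)\,e^{\vartheta-ny}\,dy.
\end{equation}
The last formula also holds for $g=1$ and $g=0$, where $N_1$ is a point
or empty.

Suppose first that $\theta_1,\ldots,\theta_r\ll\theta_0\ll1$. If $e=1$,
then $N$ is a $(\PP^1)^{r+1}$-bundle over $N_1$, with relative tangent
classes $-2y_i$. To integrate over the fibers, we divide by these
classes and sum over $y_i=\pm y$. The symmetry $(y,n)\mapsto(-y,-n)$
shows that opposite choices of all signs give equal residues. So we may
take $y_0=y$ and multiply by two, and \eqref{eq:odd} gives the claim. If
$e=0$, we pass to the kernel of $E\to E_{x_0}/\ell$. This again makes
$N$ a $(\PP^1)^{r+1}$-bundle over $N_1$. It replaces $n$ by $n+\f12$ and
the tangent class $-2y_0$ by $2y_0$, and the claim follows in the same
way.

Now let the weights cross a single wall, so that
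$n+\theta_0+\sum\sig_i\theta_i$ becomes positive for one pair
$(\sig,n)$. Write $L\oplus L'$ for the split parabolic bundles
parametrized by $J_{\sig,n}$. The moduli space changes by the flip that
replaces $\PP(U_+)$ with $\PP(U_-)$, where $U_+=\on{Ext}^1(L',L)$ and
$U_-=\on{Ext}^1(L,L')$ are the bundles of parabolic extensions
\cite{bh,th2}. By the residue formula for a flip \cite{kal}, the
integral changes by
$$ -\Res_{y=0}\int_J\f{f_\sig(n,y)\,e^{\vartheta-ny}}
{e_T(U_+)\,e_T(U_-)}\ d(2y). $$
The bundles $U_\pm$ have weights $\pm2y$, and ranks
$g-1-2n+\#\{i:\sig_i=-1\}$ and $g+2n+\#\{i:\sig_i=1\}$ respectively. The
factors $\exp(\pm2\vartheta/y)$ in their Euler classes cancel, leaving
$$ e_T(U_+)\,e_T(U_-)=-2\eps\,y\,(-4y^2)^{g-1}\prod_{i=1}^r(-2\sig_iy). $$
Thus the integral changes by exactly the term $(\sig,n)$ that enters the
right side of the formula.
\end{proof}

\end{document}
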